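# The subgroup growth spectrum of pro-$p$ groups: Shalev's gap is sharp, and there is no other

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shalev proved that a pro-$p$ group with at most $n^{c\log_p n}$ subgroups of index at most $n$, where $c<1/8$, is $p$-adic analytic. For every prime $p$ we give non-analytic pro-$p$ groups with subgroup growth $n^{\frac18\log_p n+O(1)}$. This solves Mann's problem on the optimal constant. We also show that every growth type between $n^{\log n}$ and $2^n$, both ends included, is realised by a just infinite pro-$p$ group. This completes the solution of the gap problem of Lubotzky and Segal and answers questions of Barnea and Schlage-Puchta. The inequality behind the first result also proves Pflueger's conjecture on the effective weight of numerical semigroups.

## 1. Introduction

Fix a prime $p$ and write $\log=\log_p$. Subgroups of profinite groups are closed, and generation is topological. Let $s_n(G)$ be the number of open subgroups of index at most $n$ in $G$.

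The group $G$ has *growth type* $f$ if, for some $a,b>0$, we have $s_n(G)\le f(n)^a$ for all large $n$ and $s_n(G)\ge f(n)^b$ for infinitely many $n$. The type is *strict* if the lower bound holds for all large $n$. An infinite profinite group is *just infinite* if every nontrivial normal subgroup is open.

### Previous results

A finitely generated pro-$p$ group has at most exponential subgroup growth. The growth is polynomially bounded exactly when the group is $p$-adic analytic [LM]. Shalev [Sh] discovered a gap: if $s_n(G)\le n^{c\log n}$ for some $c<1/8$ and all large $n$, then $G$ is $p$-adic analytic. This raises two questions.

*Where does the gap end?* Mann asked for the supremum $c_p$ of the constants $c$ for which Shalev's conclusion holds. Barnea and Guralnick [BG] proved $c_p\le1/2$ for odd $p$, using $SL_2^1(\mathbb F_p[[t]])$; see also [CKR]. The bounds $1/8\le c_p\le 1/2$ are the best published ones known to me.

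*Are there further gaps?* This was asked by Lubotzky and Segal [LS, Open Problems]. After examples of Segal–Shalev and Klopsch (see [LS, Chapter 9]), Barnea and Schlage-Puchta [BS] realised all types between $n^{(\log n)^2}$ and $2^n$, and the strict types $n^{(\log n)^k}$ for integers $k\geq1$. They left open the range between $n^{\log n}$ and $n^{(\log n)^2}$ (their Problem 4).

Their examples above type $n^{\log n}$ are wreath products and are not just infinite. They asked which types occur for just infinite pro-$p$ groups, and whether exponential growth is possible (Problem 2; see also [V, Remark 3.7]).

### New results

**Theorem A.** *For every prime $p$ there is a finitely generated pro-$p$ group $G$, not $p$-adic analytic, with*
$$s_n(G)=n^{\frac18\log n+O(1)}.$$
*Hence $c_p=1/8$ for every $p$.*

The examples come from division algebras of large prime degree over $\mathbb F_p((t))$. The proof also covers the Nottingham group for all sufficiently large $p$. I recall that work of Barnea, Klopsch and Schlage-Puchta on Mann's problem, concerning the Nottingham group, was announced in lectures. I know of no written account and use nothing from it, but I claim no priority for that example.

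**Theorem B.** *Let $p$ be any prime.*

1. *Let $f$ be nondecreasing, with $n^{c\log n}\le f(n)\le C^n$ for some $c,C>0$ and all large $n$. Then some just infinite pro-$p$ group with at most three generators has growth type $f$.*
2. *The type can be made strict if $f(n)=2^n$. It can also be made strict if $f(n)=n^{h(\log n)\log n}$, where $h\ge1$ is nondecreasing and $h(2x)=O(h(x))$.*

Thus Shalev's gap is the only gap above polynomial growth, even among just infinite groups. For example, $n^{\log n\log\log n}$ is a strict type, and so is $n^{(\log n)^\alpha}$ for each real $\alpha\ge1$.

A *numerical semigroup* is a cofinite submonoid $S$ of the nonnegative integers. Its *genus* is the number of gaps, that is, of positive integers outside $S$. Its *effective weight* $\operatorname{ewt}(S)$ counts pairs $i<j$ with $i$ a minimal generator and $j$ a gap. Pflueger introduced this invariant to study Weierstrass points. He conjectured the following bound, showed that it would be sharp, and verified it up to genus $50$ [P, Conjecture 1.7].

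**Theorem C.** *Every numerical semigroup $S$ of genus $g$ satisfies $\operatorname{ewt}(S)\le\lfloor(g+1)^2/8\rfloor$.*

Section 2 proves a version of Theorem C that tolerates errors. Section 3 applies it to graded Lie algebras, whose use for counting subgroups goes back to [LSh] and [BG]. Sections 4 and 5 prove Theorem B and are independent of Sections 2 and 3.

## 2. A stable effective weight inequality

Intervals in this section consist of integers. We write $x_+=\max(x,0)$, and $c(I)=\sum_{i\in I}c_i$, and similarly for other sequences.

Let $\mu\ge1$ and $F\ge2\mu-1$ be integers, and let $\rho>0$ and $\Delta\ge0$ be real. For $\mu\le i\le F$ let $k_i,c_i,e_i$ be nonnegative integers with $e_i\le k_i$, and with $e_i=k_i$ for $i<2\mu$. They will count elements, gaps and generators in degree $i$. Put $J=[\mu,F-\mu]$, which may be empty, and assume:

* **(a)** $c_i\le1+\Delta$ for all $i$, and $\big|k(I)+c(I)-\rho|I|\big|\le\Delta$ for every interval $I\subseteq[\mu,F]$.
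* **(b)** $\sum_{i\in J}(c_{i+\mu}+e_{i+\mu}-c_i)_+\le\Delta$.
* **(c)** If $n=F$ or $c_n+e_n>0$, then $k(I)\le c(n-I)+\Delta$ for every interval $I\subseteq[\mu,n-\mu]$.

Define
$$r=\rho\mu,\qquad M=\rho|J|,\qquad \Gamma=r+c([\mu,F]),\qquad w=\sum_{i<j}e_ic_j .$$

**Proposition 2.1.** *There are absolute constants $\varepsilon,C>0$ such that:*

1. $M\le2\Gamma+2\Delta$;
2. $w\le\Gamma^2/8-\varepsilon M\Gamma+C(\Delta+1)\Gamma$;
3. *if $\Delta=0$, then $w\le\Gamma^2/8+1/3$.*

*Proof.* All implied constants in this proof are absolute. Since $F-J=J$, conditions (a) and (c) give
$$M\le2c(J)+2\Delta, \tag{1}$$
which proves part 1.

Put $E(x)=e([\mu,x])$, so that $w=\sum_jc_jE(j-1)$. Let
$$I_0=J\cap[\mu,2\mu-1],\qquad a=k(I_0),\qquad b=c(I_0).$$
Call $i\in I_0$ *saturated* if $c_{i+\mu}+e_{i+\mu}=0$. Let $z_0$ be the sum of $c_i$ over saturated $i$. Put $z=\min(z_0,a)$ and $y=a-z$, so $y$ is a nonnegative integer.

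**Step 1: windows.** Let $2\mu-1\le x\le F$. Sum $c_n+e_n$ over $[\mu,x]$, using (a) for $n<2\mu$ and (b) for the remaining terms. This gives
$$E(x)+c([\mu,x])\le r+c([\mu,x-\mu])+2\Delta,$$
that is,
$$E(x)+c((x-\mu,x])\le r+2\Delta. \tag{2}$$
Each saturated $i\le x-\mu$ saves $c_i$ in this estimate. Hence
$$E(x)+c((x-\mu,x])\le r-z+2\Delta\qquad\text{if } I_0\subseteq[\mu,x-\mu]. \tag{3}$$

If $\Delta\ge r$, then (2) gives $w\le3\Delta\Gamma$, and part 2 follows from part 1 for any $\varepsilon\le1/16$. So assume $\Delta<r$. Then $a,b,y,z=O(r)$, and $r\le\Gamma$.

We shall find a number $R$ such that
$$\frac{\Gamma^2}8-w\ge R-\frac y2-O(\Delta\Gamma),\qquad R\ge\frac{y^2}6,\qquad M\Gamma=O(R+\Delta\Gamma). \tag{4}$$
The first and third statements imply part 2. The first two imply part 3, because $y^2/6-y/2\ge-1/3$ for integers $y$.

**Step 2: the initial interval.** We first show $a\le b+4\Delta$. If $|J|\le\mu$, then $I_0=J$ and this follows from (c). If $|J|>\mu$, then (c) and (2), applied at $x=F-\mu$, give
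$$a\le c(F-I_0)+\Delta\le r-a+3\Delta. \tag{5}$$
The claim then follows from $a+b\ge r-\Delta$.

List the elements $j\in I_0$ in increasing order, each with multiplicity $c_j$. Every entry satisfies $E(j-1)\le a$. If the $t$-th entry $j$ is unsaturated, then (c) with $n=j+\mu$ also gives
$$E(j-1)\le k([\mu,j])\le c([\mu,j])+\Delta\le t+2\Delta.$$
Exactly $z_0$ of the $b$ entries are saturated. So $w_0=\sum_{j\in I_0}c_jE(j-1)$ satisfies
$$ab-w_0\ge\sum_{t=z_0+1}^b(a-t)_+-2\Delta b\ge\frac{y^2-y}2-O(\Delta r). \tag{6}$$
The last step uses $a\le b+4\Delta$.

**Step 3: the case $|J|\le\mu$.** Put $u=c((F-\mu,F])$. Then $\Gamma=r+b+u=O(r)$, and (3) gives
$$w\le w_0+u(r-z-u)+O(\Delta r).$$
Direct expansion, with $y=a-z$, verifies the identities
$$\frac{(r+b+u)^2}8-u(r-z-u)=\frac{(9u-3r+b+4z)^2}{72}+\frac{(b+z)(3r+b-2z)}9,$$
$$\frac{(b+z)(3r+b-2z)}9-ab+\frac{y^2}2=\frac{(b+z)(r-a-b)}3+\frac{(3a-2b-2z)^2+(2b-z)^2}{18}.$$
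We have $a+b\le M+\Delta$ and $M\le r$. By (6), the first statement of (4) therefore holds with
$$R=\frac{b(r-M)}3+\frac{(3a-2b-2z)^2+(2b-z)^2}{18}.$$
The two squared quantities add up to $3y$, so $R\ge y^2/4$. Also $2b-z\ge b$, and $b\ge M/2-\Delta$ by (1). Hence
$$R\ge\frac{M(r-M)}6+\frac{M^2}{72}-O(\Delta r)\ge\frac{Mr}{72}-O(\Delta r).$$
This proves (4) in this case.

**Step 4: the case $|J|>\mu$.** We start from the identity
$$\frac{\Gamma^2}8-w=\frac{(\Gamma-2r)^2}8+\sum_{j=\mu}^Fc_j\Big(\frac r2-E(j-1)\Big). \tag{7}$$
Let $\nu=\lfloor|J|/\mu\rfloor$, $B_i=[i\mu,(i+1)\mu-1]$ and $B_i'=F-B_i$. For $1\le i\le\nu$, both $B_i$ and $B_i'$ lie in $J$. Define
$$N_i=\sum_{j\in B_i}c_j\Big(\frac r2-E(j-1)\Big)_+\quad(1\le i\le\nu),$$
$$P_i=\sum_{j\in B_i'}c_j\Big(E(j-1)-\frac r2\Big)_+\quad(0\le i\le\nu).$$
The part of $[\mu,F]$ not covered by $B_0',\dots,B_\nu'$ lies in $B_1=I_0$. There $E\le a\le r/2+3\Delta/2$, by (5). Thus the sum in (7) is at least
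$$\sum_{i=1}^\nu(N_i-P_i)-P_0-O(\Delta r).$$

For $1\le i\le\nu$ put $\eta_i=c(B_i)-r/2$. By (2), $E\le r/2-\eta_i+2\Delta$ on $B_i$, so
$$N_i\ge\frac r2(\eta_i)_+-O(\Delta r).$$
By (c) and (a), $u=c(B_i')$ satisfies $u\ge r/2-\eta_i-2\Delta$. Applying (2) to $B_i'$, we get
$$P_i\le u\Big(\frac r2-u\Big)_++O(\Delta r)\le\frac r2(\eta_i)_++O(\Delta r).$$
Hence $N_i-P_i\ge-O(\Delta r)$.

For $i=1$ we can do better. Put $\eta=\eta_1=b-r/2$. Then $r/2-a=\eta+O(\Delta)$ by (a), and so $\eta\ge-O(\Delta)$ by (5). By (6),
$$N_1\ge\frac{br}2-w_0\ge\Big(\frac r2+\eta\Big)\eta+\frac{y^2-y}2-O(\Delta r).$$
Therefore $N_1-P_1\ge\eta^2+(y^2-y)/2-O(\Delta r)$.

Finally, (3) with $u=c(B_0')$ gives
$$P_0\le u\Big(\frac r2-z-u\Big)_++O(\Delta r)\le\frac{(\eta+y)^2}4+O(\Delta r).$$
The errors add up to $O(\nu\Delta r)$, which is $O(\Delta\Gamma)$ since $\nu r\le M\le4\Gamma$. So the first statement of (4) holds with $R=(\Gamma-2r)^2/8+Q$, where
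$$Q=\eta^2+\frac{y^2}2-\frac{(\eta+y)^2}4=\frac{(3\eta-y)^2}{12}+\frac{y^2}6.$$
The second statement of (4) is now clear.

For the third, it suffices to prove $\Gamma^2=O(R+\Delta\Gamma)$. If $|\Gamma-2r|\ge r/4$, then $\Gamma\le9|\Gamma-2r|$ and we are done. Otherwise $M<7r$ by part 1. Then $[2\mu,F]$ is covered by seven windows $(x-\mu,x]$ with $3\mu-1\le x\le F$. By (3), the sum of $c$ over each is at most
$$r-z-a+2\Delta=2\eta+y+O(\Delta).$$
Consequently
$$r/4\le\Gamma-3r/2\le15\eta+7y+O(\Delta).$$
Since $Q$ is positive definite in $(\eta,y)$ and $\Gamma<9r/4$, we obtain $\Gamma^2=O(Q+\Delta^2)$. This proves (4). ∎

**Proof of Theorem C.** Let $\mu$ be the least positive element of $S$. Let $F\ge2\mu-1$ be least such that no gap exceeds $F$. Take $k_i,c_i,e_i$ to be the indicator functions of elements, gaps and minimal generators, with $\rho=1$ and $\Delta=0$.

Condition (a) is clear. Condition (b) holds because $i+\mu$ is a decomposable element whenever $i$ is a positive element. Condition (c) holds because a gap or a minimal generator is not a sum of two positive elements.

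Here $\Gamma=g+1$, so $\operatorname{ewt}(S)\le(g+1)^2/8+1/3$. The fractional part of $(g+1)^2/8$ is $0$, $1/8$ or $1/2$, and the theorem follows. ∎

## 3. The constant 1/8

Write $\sigma_G(m)=\log s_{p^m}(G)$.

Let $G=G_1\ge G_2\ge\cdots$ be open normal subgroups of a pro-$p$ group, with trivial intersection, such that $[G_i,G_j]\le G_{i+j}$ and $G_i^p\le G_{2i}$. Put $L_i=G_i/G_{i+1}$. Then $L=\bigoplus_iL_i$ is a graded Lie algebra over $\mathbb F_p$.

Suppose there are constants $\rho,\delta,B>0$ such that the following hold for all finite intervals $I$ of positive integers.

* **(L1)** $\big|\sum_{i\in I}\dim L_i-\rho|I|\big|\le B$.
* **(L2)** For every $s$ and every nonzero $x\in L_s$,
$$\sum_{i\in I}\dim\big(L_{i+s}/[x,L_i]\big)\le\delta\rho|I|+B.$$
* **(L3)** For every $n$ with $I\subseteq[1,n-1]$ and every nonzero linear form $\lambda$ on $L_n$,
$$\sum_{i\in I}\dim\{x\in L_i:\lambda([x,L_{n-i}])=0\}\le\delta\rho|I|+B.$$

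**Proposition 3.1.** *There is an absolute constant $\delta_0>0$ such that $\delta\le\delta_0$ implies $\sigma_G(m)=m^2/8+O(m)$.*

*Proof.* Take $\delta_0=\min(1/4,\varepsilon/C)$, with $\varepsilon,C$ from Proposition 2.1. Implied constants may now depend on $G$ and its filtration.

Let $H$ have index $p^m$, with $m\ge1$. The spaces $K_i=(H\cap G_i)G_{i+1}/G_{i+1}$ form a graded subalgebra $K$ of codimension $m$ in $L$. Put
$$k_i=\dim K_i,\qquad c_i=\dim L_i/K_i,\qquad e_i=\dim K_i/[K,K]_i .$$
Let $\mu$ be least with $K_\mu\ne0$. Let $F\ge2\mu-1$ be least with $c_i=0$ for all $i>F$. Clearly $e_i=k_i$ for $i<2\mu$. We check (a)–(c) with $\Delta=\delta M+B+\rho$.

Condition (a) follows from (L1). For (b), choose $0\ne x\in K_\mu$. Then
$$c_{i+\mu}+e_{i+\mu}\le\dim L_{i+\mu}/[x,K_i]\le c_i+\dim L_{i+\mu}/[x,L_i],$$
and we apply (L2).

For (c), suppose $c_n+e_n>0$, and choose $\lambda\ne0$ vanishing on $[K,K]_n$. The map
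$$K_i\to(L_{n-i}/K_{n-i})^*,\qquad x\mapsto\lambda([x,\cdot\,]),$$
has its kernel inside the space in (L3). Summing over $i\in I$ gives (c). For $n=F$, either $c_F>0$ or the condition is vacuous.

By (L1), $\Gamma=m+O(1)$. Part 1 of Proposition 2.1 and $\delta\le1/4$ give $M=O(m)$, and hence $F=O(m)$. The $L_i$ have bounded dimension, so there are only $p^{O(m)}$ possibilities for $K$. Part 2 and $C\delta\le\varepsilon$ give
$$w\le m^2/8+O(m).$$

We claim that at most $p^w$ subgroups $H$ give the same $K$. Suppose that $K$ and $HG_j$ are known, and let $Z$ be the preimage of $K_j$ in $G_j$. Then $HG_{j+1}/Z$ is a complement to the central subgroup $G_j/Z\cong\mathbb F_p^{c_j}$ of $HG_j/Z$. The number of complements is at most $|\operatorname{Hom}(HG_j/G_j,\mathbb F_p^{c_j})|$.

The graded Lie algebra of $HG_j/G_j$ is generated by $\sum_{i<j}e_i$ homogeneous elements, and their lifts generate the group. So there are at most $p^{c_j\sum_{i<j}e_i}$ choices for $HG_{j+1}$. Multiplying over $j$ proves the claim, since $H=\bigcap_jHG_j$. Summing over all indices up to $p^m$ gives the upper bound.

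The lower bound is the standard count of subspaces. Take $n=\lceil3m/(4\rho)\rceil$. Both $\log|G:G_n|$ and the rank of the elementary abelian group $G_n/G_{2n}$ are $3m/4+O(1)$. The subspaces of codimension $m-\log|G:G_n|=m/4+O(1)$ give at least $p^{m^2/8-O(m)}$ subgroups of index $p^m$. ∎

**Proof of Theorem A.** Choose a prime $\ell\ne p$ with $\ell-1/\ell\ge1/\delta_0$. Let $\phi$ be the Frobenius automorphism of $\mathbb F_{p^\ell}$. Let $\mathcal O$ be the ring of skew power series $\sum_{i\ge0}a_i\pi^i$ over $\mathbb F_{p^\ell}$, with $\pi a=\phi(a)\pi$. Put $t=\pi^\ell$. Then $\mathcal O$ is the maximal order of a division algebra of degree $\ell$ over $\mathbb F_p((t))$. Set
$$G=(1+\pi\mathcal O)/(1+t\mathbb F_p[[t]]),$$
and let $G_i$ be the image of $1+\pi^i\mathcal O$. This filtration has the required commutator and power properties.

Let $A=\bigoplus_{i\in\mathbb Z}A_i$, with $A_i=\mathbb F_{p^\ell}\pi^i$, be the skew Laurent polynomial ring. Then $L_i=A_i$ if $\ell\nmid i$, and $L_i=A_i/\mathbb F_p\pi^i$ if $\ell\mid i$. The bracket is induced by
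$$[a\pi^s,b\pi^i]=\big(a\phi^s(b)-b\phi^i(a)\big)\pi^{s+i}.$$
So (L1) holds with $\rho=\ell-1/\ell$.

For every noncentral homogeneous element $\xi=a\pi^s$ of $A$, we claim that
$$\sum_{i\in I}\dim\{x\in A_i:[\xi,x]=0\}\le|I|+\ell. \tag{8}$$
If $\ell\nmid s$, the ratio of two nonzero solutions $b$ of $a\phi^s(b)=b\phi^i(a)$ is fixed by $\phi^s$, and so lies in $\mathbb F_p$. Each summand is then at most $1$. If $\ell\mid s$, then $a\notin\mathbb F_p$. The summand is then $\ell$ when $\ell\mid i$, and $0$ otherwise. This proves (8).

The kernel and cokernel of $\operatorname{ad}\xi:A_i\to A_{i+s}$ have equal dimension. Hence (8) gives (L2) with $\delta=1/\rho$ and $B=\ell$.

For (L3), put $\tau(\sum a_i\pi^i)=\operatorname{Tr}_{\mathbb F_{p^\ell}/\mathbb F_p}(a_0)$. The form $\tau(uv)$ is symmetric and pairs $A_i$ perfectly with $A_{-i}$. A nonzero form on $L_n$ is thus given by $\lambda(v)=\tau(\xi v)$, with $\xi=a\pi^{-n}\ne0$.

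This $\xi$ is noncentral. That is clear if $\ell\nmid n$. If $\ell\mid n$, then $\operatorname{Tr}(a)=0$, so $a\notin\mathbb F_p$ because $\ell\ne p$. Since $\lambda([x,v])=\tau([\xi,x]v)$, the space in (L3) is the image of the centraliser of $\xi$ in $A_i$. So (8) gives (L3).

Proposition 3.1 yields the stated growth. The group is finitely generated because it has finitely many subgroups of index $p$. It is not $p$-adic analytic because its growth is not polynomial. Together with Shalev's theorem, this gives $c_p=1/8$. ∎

For the Nottingham group with its congruence filtration, $L_i=\mathbb F_pv_i$ and $[v_i,v_j]=(j-i)v_{i+j}$. If $p$ is odd, the nonzero terms in (L2) and (L3) each lie in a single residue class modulo $p$. So the hypotheses hold with $\rho=1$ and $\delta=1/p$, and the same asymptotic holds for $p\ge1/\delta_0$.

## 4. Just infinite groups of intermediate subgroup growth

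Let $d(U)$ be the minimal number of generators of $U$, and $\Phi(U)$ its Frattini subgroup. For a finitely generated pro-$p$ group $G$, put $d^*(m)=\max\{d(U):|G:U|\le p^m\}$. Counting subspaces of Frattini quotients, and counting maximal subgroups, gives the standard bounds
$$y\big(d^*(m-y)-y\big)\le\sigma_G(m)\le\sum_{j<m}d^*(j)\qquad(0\le y\le m). \tag{9}$$

Our groups are variants of the Gupta–Sidki groups [GS]. The commutator arguments in §4.1 are standard for branch groups [G]. Varying the degrees of the tree to control subgroup growth is an idea of Segal [Se], who used simple groups. Lemma 4.3 sharpens the recursion of [BS].

### 4.1 The groups

Put $q=p^4$. Choose a set $\mathcal S\subseteq\{3,7,11,\dots\}$ and integers $k_n\ge4$ for $n\ge0$, with $k_n=4$ for $n\notin\mathcal S$. Put $q_n=p^{k_n}$ and $a_n=k_0+\dots+k_{n-1}$.

Let $T_n$ be the rooted tree in which the children of a vertex of level $i$ are indexed by $\mathbb Z/q_{n+i}$. Let $V_n$ be level $n$ of $T_0$, ordered lexicographically, so $|V_n|=p^{a_n}$. We write $g|_v$ for the section of an automorphism $g$ at a vertex $v$. An automorphism fixing the first level is written as the tuple of its sections there.

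Let $\alpha_n$ permute the first-level subtrees of $T_n$ cyclically, with trivial sections. Define recursively
$$\beta_n=(\alpha_{n+1},\alpha_{n+1}^{-1},\beta_{n+1},\beta_{n+1}^{-1},1,\dots,1).$$
These elements lie in the iterated wreath product of the groups $\mathbb Z/q_{n+i}$, which is a pro-$p$ group. In this section $G_n$ denotes the closed subgroup they generate. Put $K_n=[G_n,G_n]$ and $G=G_0$.

**Lemma 4.1.** *The group $K_n$ fixes the first level and projects onto $G_{n+1}$ in each coordinate. Moreover $K_{n+1}^{q_n}\le[K_n,K_n]$, where the exponent denotes a direct power, and $|G_n:K_n|\le q_n^2$.*

*Proof.* The action on the first level is cyclic, so $K_n$ fixes that level. Omitting the subscripts $n+1$, the element $\gamma=\beta_n(\beta_n^{\alpha_n^4})^{-1}$ of $K_n$ is
$$(\alpha,\alpha^{-1},\beta,\beta^{-1},\alpha^{-1},\alpha,\beta^{-1},\beta,1,\dots,1).$$
Its cyclic shifts prove the statement about projections.

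Since $q_n\ge16$, the supports of $\gamma$ and of its shift by seven places meet in exactly one coordinate. Their commutator has $[\beta,\alpha]$ in that coordinate and is trivial elsewhere. Conjugating by $K_n$ and by $\alpha_n$ gives $K_{n+1}^{q_n}\le[K_n,K_n]$.

The product of the $q_n$ shifts of $\beta_n$ has all its coordinates in $K_{n+1}$, so it lies in $K_n$. Hence $\beta_n^{q_n}\in K_n$, which gives the index bound. ∎

It follows that $G$ is transitive on every level. The subgroups $N_n=K_n^{V_n}$ are open and normal in $G$, and $N_{n+1}\le[N_n,N_n]\le\Phi(N_n)$. We write $K_v$ for the factor of $N_n$ at $v\in V_n$.

The group $G$ is just infinite. Indeed, suppose that an element $g$ of a normal subgroup $A$ moves $v\in V_n$. For $x,y\in K_v$ we have $[x,y]=[[g,x],y]\in A$. By transitivity,
$$A\ge[N_n,N_n]\ge N_{n+1}. \tag{10}$$

### 4.2 Generators of open subgroups

For integers $x$, define
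$$\psi_{a,k}(x)=\begin{cases}0,&x\le0,\\ p^x,&1\le x\le k,\\ p^k\min(x/k,\,p^a),&x\ge k,\end{cases}$$
and put $\psi_n=\psi_{a_n,k_n}$. These functions are nondecreasing and satisfy $\psi_{a,k+1}\le p\psi_{a,k}$. For $x\ge1$ they also satisfy $\psi_{a,k}(x+1)\le p\psi_{a,k}(x)$ and $\psi_{a,k}(x)\le xp^k/k$.

In this subsection all constants depend only on $p$.

**Lemma 4.2.** *For all $m$ and $n$, we have $d^*(m)\ge\psi_n(m-a_n)/8$.*

*Proof.* Write $k=k_n$ and $x=m-a_n$. We may assume $x\ge1$.

Let $\chi:G_{n+1}\to\mathbb F_p$ be the first-level rotation reduced modulo $p$. If $O$ is an orbit of a subgroup $U\le G$ on $V_{n+1}$, then $g\mapsto\sum_{w\in O}\chi(g|_w)$ is a homomorphism $U\to\mathbb F_p$.

Fix $v\in V_n$, and identify functions on its children with $\mathbb F_p[X]/(X^{q_n}-1)$. The vectors $(\chi(g|_w))_w$ with $g\in K_v$ form an ideal. It contains $(1-X)^2$, which comes from a commutator of $\beta_n$ and $\alpha_n$. So it has codimension at most $2$.

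Consequently, suppose that $U\ge N_n$ fixes $t$ vertices of $V_n$ and has $o$ orbits on the children of each of them. Then $d(U)\ge t(o-2)$.

If $x\le k$, take the subgroup of the stabiliser of $v$ that rotates its children by multiples of $p^x$. It has index $p^m$ and needs at least $\max(1,p^x-2)\ge p^x/4$ generators. The subgroup for $x=k$ also settles the range $k\le x\le2k$.

If $x\ge2k$, put $t=\min(\lfloor x/(2k)\rfloor,p^{a_n})$. Let $U$ be the pointwise stabiliser of the children of the first $t$ vertices of $V_n$. These $t$ vertices have at most $1+t/(q_i\cdots q_{n-1})$ ancestors at level $i<n$. Therefore
$$\log|G:U|\le tk+\sum_{i<n}k_i\Big(1+\frac t{q_i\cdots q_{n-1}}\Big)\le a_n+2tk\le m.$$
Finally, $d(U)\ge t(p^k-2)\ge\psi_n(x)/8$. ∎

For the upper bound we cut subgroups into pieces. Let $Y$ be an open subgroup of an ordered finite product $\prod_vK_v$. Its *piece* at $v$ consists of the $v$-coordinates of those elements of $Y$ whose earlier coordinates are trivial. The pieces are the factors of a normal series of $Y$, and the product of their indices is the index of $Y$.

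Put $D=q^2+1$. By Schreier's bound, $d(K_n)\le D$ for even $n$.

**Lemma 4.3.** *Let $n$ be even, $Q=q_{n+1}$, and $N=K_{n+2}^{qQ}\le\Phi(K_n)$. Let $H$ be a proper open subgroup of $K_n$, so that $|K_n:HN|=p^j$ with $j\ge1$. Let $H_v$ be the pieces of $H\cap N$, and let $\mathcal B$ be the set of $v$ for which $H_v$ is proper. Then*
$$d(H)+qD\le O\big(\min(p^j,Q)\big)+\sum_{v\in\mathcal B}\big(d(H_v)+qD\big).$$

*Proof.* Put $Y=H\cap N$ and $d_0=d(K_{n+2})$. Let $\bar Y$ be the image of $Y$ in $\bar N=N/\Phi(N)$. Considering the pieces gives
$$\dim\bar Y\ge(qQ-|\mathcal B|)d_0,\qquad d(Y)\le(qQ-|\mathcal B|)d_0+\sum_{v\in\mathcal B}d(H_v).$$
Thus $\bar Y$ has codimension at most $D|\mathcal B|$, and the kernel of $Y/\Phi(Y)\to\bar Y$ has dimension at most $\sum_{\mathcal B}d(H_v)$. Denoting coinvariants by a subscript, we obtain
$$d(H)\le d(HN/N)+\dim\bar Y_H+\sum_{v\in\mathcal B}d(H_v). \tag{11}$$

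Schreier's bound gives $d(HN/N)\le Dp^j$. Also, $G_n/N$ has a normal series whose factors embed in $\mathbb Z/q$, $(\mathbb Z/Q)^q$ and $(G_{n+2}/K_{n+2})^{qQ}$. So $d(HN/N)\le1+q+2qQ$. The first term of (11) is therefore $O(\min(p^j,Q))$.

For each of the $q$ first-level vertices $i$, choose $g_i\in K_n$ with section $\alpha_{n+1}$ at $i$. A subgroup of index $p^j$ in a pro-$p$ group contains all $p^j$-th powers. Hence $A=\langle g_i^{p^j}\rangle$ lies in $HN$. It has at most $q\min(p^j,Q)$ orbits on the factors of $N$, so $\dim\bar N_A\le Dq\min(p^j,Q)$.

Since $A$ has $q$ generators, $\dim[\bar N,A]\le\dim[\bar Y,A]+q\dim(\bar N/\bar Y)$. As $N$ acts trivially on $\bar N$, it follows that
$$\dim\bar Y_H\le\dim\bar Y_A\le Dq\min(p^j,Q)+qD|\mathcal B|.$$
Substituting in (11) proves the lemma. ∎

The next lemma shows that, up to a constant factor, a subgroup needs index at least $|V_s|$ to be affected by level $s$.

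**Lemma 4.4.** *Let $s\in\mathcal S$ and $n=s-1$. If an open subgroup $U\le G$ does not contain $N_n$, then $\log|G:UN_n|\ge a_s-O(1)$.*

*Proof.* Put $W=UN_n$. If $W\ge N_{n-1}$, then $N_{n-1}=(U\cap N_{n-1})N_n$. Since $N_n\le\Phi(N_{n-1})$, this gives $U\ge N_{n-1}$, a contradiction. Hence the set
$$\mathcal B=\{w\in V_{n-2}:[K_w,K_w]\not\le W\}$$
is nonempty. It is invariant under $WN_{n-2}$, so $|G:WN_{n-2}|\ge|V_{n-2}|/|\mathcal B|$.

Put $I=|N_{n-2}:W\cap N_{n-2}|$. For $x\in K_{n-2}$, let $x_w$ be its copy in $K_w$, and colour $w$ by the coset $(W\cap N_{n-2})x_w$. Call $w$ *rare for $x$* if its colour occurs at most twice. At most $2I$ vertices are rare for a given $x$.

Rareness depends only on the image of $x$ in $K_{n-2}/K_n^{q^2}$. This group has bounded order, because $q_{n-2}=q_{n-1}=q_n=q$. So only $O(I)$ vertices are rare for some $x$.

Suppose that $w$ is never rare. Given $x$ and $y$, choose $w',w''$ such that $w,w',w''$ are distinct and both $x_wx_{w'}^{-1}$ and $y_wy_{w''}^{-1}$ lie in $W$. The commutator of these two elements is $[x,y]_w$. Thus $w\notin\mathcal B$.

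Therefore $|\mathcal B|=O(I)$. It follows that $|G:W|=I\,|G:WN_{n-2}|$ is at least a positive constant times $|V_{n-2}|=p^{a_s-12}$. ∎

**Proposition 4.5.** *There is an integer $C$ with the following property. For every $U\le G$ of index $p^m$, there are integers $x_s\ge0$, indexed by $s\in\mathcal S$, such that*
$$\sum_sx_s\le m,\qquad x_s\le(m-a_s+C)_+,\qquad d(U)\le C\Big(1+m+\sum_s\psi_s(x_s)\Big).$$

*Proof.* We attach a subgroup $U_v\le K_v$ to each vertex $v$ of even level $|v|$. At the root take $U\cap K_0$. Given $U_v$, let $N$ be the product of the $K_w$ over the grandchildren $w$ of $v$, and let the $U_w$ be the pieces of $U_v\cap N$. Put $j_v=\log|K_v:U_vN|$. Then
$$\log|K_v:U_v|=j_v+\sum_w\log|K_w:U_w|,$$
and $j_v\ge1$ whenever $U_v$ is proper. So $\sum_vj_v\le m$, and only finitely many $U_v$ are proper.

We have $d(U)\le2+d(U\cap K_0)$. Iterating Lemma 4.3 gives
$$d(U)=O\Big(1+\sum_{v:\,j_v\ge1}\min(p^{j_v},q_{|v|+1})\Big).$$
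The vertices with $|v|+1\notin\mathcal S$ contribute at most $qm$.

For $s\in\mathcal S$, put $x_s=\sum_{v\in V_{s-1}}j_v$. The contribution of $V_{s-1}$ is at most each of $p^{x_s}$, $x_sp^{k_s}/k_s$ and $p^{a_s+k_s}$. So it is at most $\psi_s(x_s)$.

It remains to bound $x_s$. Induction on even $n$ shows that, for $v\in V_n$, the group $U_v$ contains the piece at $v$ of $U\cap N_n$. Indeed, let $g\in U\cap N_{n+2}$ be trivial in all coordinates before $w$, and let $v$ be the grandparent of $w$. As an element of $N_n$, $g$ is trivial before $v$, so $g|_v\in U_v$. The definition of $U_w$ then gives $g|_w\in U_w$.

Consequently $x_s\le\log|N_{s-1}:U\cap N_{s-1}|$. This is zero if $U\ge N_{s-1}$. Otherwise it equals $m-\log|G:UN_{s-1}|$, which is at most $m-a_s+O(1)$ by Lemma 4.4. ∎

### 4.3 Strict types

Let $h$ be as in Theorem B(2). Take $\mathcal S=\{2^i-1:i\ge2\}$. For $s\in\mathcal S$, let $k_s\ge4$ be least with $p^{k_s}/k_s\ge h(s)$. Then $p^{k_s}/k_s=O(h(s))$. Since $h$ is polynomially bounded, $k_s=O(\log s)$ and $a_s=4s+O(\log^2s)$.

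In Proposition 4.5, $x_s>0$ implies $s\le m+C$, and $\psi_s(x_s)=O(x_sh(s))$. Hence $d^*(m)=O(mh(m))$.

Conversely, for large $s\in\mathcal S$, Lemma 4.2 gives
$$d^*(6s)\ge\psi_s(s)/8\ge sh(s)/8.$$
Thus $d^*(m)\asymp mh(m)$. Applying (9) with $y=\lfloor cm\rfloor$ for a small $c>0$, we obtain
$$\sigma_G(m)\asymp m^2h(m). \tag{12}$$
So $G$ has strict type $n^{h(\log n)\log n}$.

### 4.4 Arbitrary intermediate types

**Proposition 4.6.** *Suppose $\varphi(m)/m^2\to\infty$ and $\liminf\varphi(m)/p^m=0$. Then $\mathcal S$ and the $k_s$ can be chosen so that $0<\limsup\sigma_G(m)/\varphi(m)<\infty$.*

*Proof.* Put $\Psi_{a,k}(m)=\sum_{j<m}\psi_{a,k}(j-a)$ and $\Psi_s=\Psi_{a_s,k_s}$. We first show that, for any choice of the parameters and all $m\ge1$,
$$\frac1{64}\sup_{s\in\mathcal S}\Psi_s(m)-m^2\le\sigma_G(m)=O\Big(m^2+\sum_{s\in\mathcal S}\Psi_s(m)\Big). \tag{13}$$

The upper bound follows from (9) and Proposition 4.5. Here we use that $\psi_s(x+C)\le p^C(\psi_s(x)+1)$, and that at most $m+C$ levels have $a_s<m+C$.

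For the lower bound, put $x=m-a_s$ and $k=k_s$. If $x\le k+1$, then $\Psi_s(m)\le2\psi_s(x-1)$, and we take $y=1$. Otherwise take $y=\lfloor(x-k)/2\rfloor$. Then $x-y\ge\max(k,x/2)$, so
$$\Psi_s(m)\le(x-k+1)\psi_s(x)\le8y\,\psi_s(x-y).$$
In both cases, (9) and Lemma 4.2 give the lower bound in (13).

After changing finitely many values, we may assume $\varphi(m)\ge qm^2$ for all $m$. Fix $a$. Then $\Psi_{a,4}\le\varphi$. On the other hand, $\Psi_{a,k}(m)\ge p^{m-a-1}$ when $k\ge m\ge a+2$. So the inequality $\Psi_{a,k}\le\varphi$ fails somewhere when $k$ is large.

Take the value of $k$ just before the first failure. Since $\Psi_{a,k+1}\le p\Psi_{a,k}$, this value $k=k(a)$ satisfies
$$\Psi_{a,k}\le\varphi\text{ everywhere},\qquad\Psi_{a,k}(m)>\varphi(m)/p\text{ for some }m>a. \tag{14}$$

Now choose $\mathcal S=\{s_1<s_2<\cdots\}$ recursively. Take $s_i\equiv3\pmod4$ so large that
$$a_{s_i}\ge\sum_{j<i}p^{a_{s_j}+k_{s_j}},$$
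and put $k_{s_i}=k(a_{s_i})$.

Given a large $m$, let $i$ be the last index with $a_{s_i}<m$. In $\sum_s\Psi_s(m)$, the later terms vanish, the $i$-th term is at most $\varphi(m)$, and the earlier terms add up to at most $ma_{s_i}\le m^2$. So $\sigma_G=O(\varphi)$ by (13).

By (13) and (14), $\sigma_G(m)\ge\varphi(m)/(64p)-m^2$ for infinitely many $m$. Since $m^2=o(\varphi(m))$, the proposition follows. ∎

## 5. A just infinite group of exponential subgroup growth

**Proposition 5.1.** *There is a just infinite pro-$p$ group $G$, generated by three elements, with $\sigma_G(m)\asymp p^m$.*

*Proof.* Take all $k_n=4$ in Section 4. Call the resulting group $P$, and put $K=[P,P]$. The group $P$ acts on the tree of words over $\mathbb Z/q$. By Lemma 4.1, the sections at any vertex of the elements of $P$ fixing that vertex make up all of $P$. Also, $K$ is transitive on each level of the subtree below each first-level vertex.

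Let $W\ge P$ be the full iterated wreath product of copies of $\mathbb Z/q$. An element of $W$ is given by a label in $\mathbb Z/q$ at every vertex, which specifies the rotation of its children.

**Construction.** Choose pairwise incomparable vertices $u_1,u_2,\dots$, with $|u_i|\ge i$, such that every vertex is comparable with some $u_i$. To do so, run through all vertices. Whenever a vertex is incomparable with all those chosen so far, choose a sufficiently deep descendant of it. Infinitely many vertices are chosen, since $\sum q^{-|u_i|}<1/2$.

Call a vertex *empty* if it lies on none of the rays $u_i000\cdots$ from the root. Descendants of empty vertices are empty. Every vertex $v$ has an empty descendant: take $u_i1$ if $v$ is an ancestor of $u_i$, and take $v1$ if $v$ is $u_i$ or a descendant of it.

We can therefore choose integers $\lambda_1<\lambda_2<\cdots$, with $\lambda_i>|u_i|$, such that every vertex of level $\lambda_i+2$ has an empty descendant at level $\lambda_{i+1}$.

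Define $x\in W$ as follows. For each $i$, give it the label $q/p$ at the vertex of level $\lambda_i$ on the ray $u_i000\cdots$, and give it the label $0$ everywhere else. The vertices with nonzero labels are pairwise incomparable, so all sections of $x$ have order dividing $p$. Its sections at empty vertices are trivial. Let $G$ be the closed subgroup generated by $P$ and $x$.

**Growth.** Summing the labels on each level gives a continuous homomorphism $\theta:W\to\prod_{j\ge0}\mathbb Z/q$.

At least $q^n/2$ vertices $w\in V_n$ are proper ancestors of some $u_i$, and $x$ fixes each of them. For these $w$, the vectors $\theta(x|_w)$ are nonzero and have disjoint supports, because the $\lambda_i$ are distinct.

Fix $v\in V_n$, and let $U$ be its stabiliser in $G$, which has index $q^n$. For each $w$ as above, some $P$-conjugate of $x$ lies in $U$ and has section at $v$ conjugate to $x|_w$. So the abelian quotient $\{\theta(g|_v):g\in U\}$ of $U$ contains an elementary abelian subgroup of rank at least $q^n/2$. Thus $d^*(4n)\ge q^n/2$.

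Schreier's bound gives $d^*(m)=O(p^m)$. Hence $\sigma_G(m)\asymp p^m$, by (9) with $y=1$.

**Just infiniteness.** Let $A$ be a nontrivial closed normal subgroup of $G$. The argument for (10) shows that $A\ge K^{V_n}$ for all large $n$. Take such an $n$ of the form $\lambda_i+1$.

Let $H$ be generated by $P$ and the sections $x|_w$ with $w\in V_n$. All level-$n$ sections of elements of $G$ lie in $H$. Conversely, the stabiliser in $G$ of any $v\in V_n$ projects onto $H$. Indeed, its projection contains $P$. Moreover, for each $w\in V_n$, a suitable product $gxg'$ with $g,g'\in P$ fixes $v$ and has its section at $v$ in $P\,x|_w\,P$.

It follows that $A\ge\tilde K^{V_n}$, where $\tilde K$ is the closed normal closure of $K$ in $H$. The stabiliser of level $n$ in $G$ lies in $H^{V_n}$. So it suffices to prove that $H/\tilde K$ is finite.

Let $S$ be the closed subgroup generated by all $P$-conjugates of the sections $x|_w$, $w\in V_n$. Then $S$ is normal in $H$, and $H=SP$. Put $l=\lambda_{i+1}-n$. By construction, each of these generators of $S$ fixes level $l$ pointwise. Moreover, below every first-level vertex, it has trivial section at some vertex of level $l$.

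For $z\in V_l$, put $S_z=\{g\in S:g|_z=1\}$. These are normal subgroups of $S$ with trivial intersection.

Let $y$ be one of the above generators and let $z\in V_l$. By the transitivity property of $K$, some $k\in K$ satisfies $y^k\in S_z$. Since $y^{-1}y^k\in S\cap\tilde K$, every $S_z$ maps onto
$$\bar S=S/(S\cap\tilde K).$$
The iterated commutator of all the $S_z$ lies in their intersection and is therefore trivial. Hence $\bar S$ is nilpotent.

The group $K$ acts trivially on $\bar S$, and $P/K$ is finite. So $\bar S$ is generated by finitely many elements of order dividing $p$. Being nilpotent, it is finite. Since $H=SP$, the quotient $H/\tilde K$ is finite too. ∎

**Proof of Theorem B.** Part 2 follows from (12) and Proposition 5.1. For part 1, put $\varphi(m)=\log f(p^m)$, so that $m^2=O(\varphi(m))$ and $\varphi(m)=O(p^m)$. There are three cases.

* If $\liminf\varphi(m)/m^2<\infty$, use (12) with $h=1$.
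* If $\liminf\varphi(m)/p^m>0$, use Proposition 5.1.
* Otherwise, use Proposition 4.6.

In each case $0<\limsup\sigma_G(m)/\varphi(m)<\infty$. Since $f$ is nondecreasing and $s_n(G)=s_{p^m}(G)$ for $p^m\le n<p^{m+1}$, the group $G$ has type $f$. ∎
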